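\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BL}{\mathbb L}\nc{\BO}{\mathbb O}\nc{\BS}{\mathbb S}
\nc{\CA}{\mathcal A}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}\nc{\CR}{\mathcal R}
\nc{\CZ}{\mathcal Z}
\nc{\fg}{\mathfrak g}\nc{\fm}{\mathfrak m}\nc{\fp}{\mathfrak p}
\nc{\ft}{\mathfrak t}\nc{\fz}{\mathfrak z}\nc{\fa}{\mathfrak a}
\nc{\fF}{\mathfrak F}\nc{\fH}{\mathfrak H}\nc{\fL}{\mathfrak L}
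\nc{\bS}{\mathbf S}\nc{\bN}{\mathbf N}\nc{\sB}{\mathsf B}\nc{\sW}{\mathsf W}
\nc{\uC}{\underline{\mathbb C}}
\nc{\Bun}{\on{Bun}}\nc{\LS}{\on{LS}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}
\nc{\IC}{\on{IC}}\nc{\Per}{\on{Per}}\nc{\Fix}{\on{Fix}}\nc{\Spec}{\on{Spec}}
\nc{\QCoh}{\on{QCoh}}\nc{\GL}{\on{GL}}\nc{\SO}{\on{SO}}\nc{\CT}{\on{CT}}
\nc{\univ}{\mathrm{univ}}\nc{\irr}{\mathrm{irr}}

\begin{document}

\title{Relative Langlands duality and periods of Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth affine wavefront spherical $G$-variety with dual hyperspherical variety $X^\vee$. Assuming the local conjecture of Ben-Zvi, Sakellaridis and Venkatesh for $Y$, we compute its global geometric periods. Let $E$ be an irreducible $G^\vee$-local system on a curve of genus at least two, with finitely many fixed points on $X^\vee$. We prove that the $Y$-period of its Hecke eigensheaf is a sum of spinor modules indexed by the fixed points, and that every liftable fixed point has multiplicity one. If $G$ is semisimple and the dual group of $Y$ is simply connected, this gives the global conjecture over all irreducible local systems, up to a line bundle and a shift.
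\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Relative Langlands duality and the Plancherel algebra}
Fix a connected complex reductive group $G$, a Borel subgroup $B$ and a maximal torus $T\subset B$, with Weyl group $W$. Throughout, $Y$ is a smooth affine spherical $G$-variety whose generic $B$-stabilizer is connected. Ben-Zvi, Sakellaridis and Venkatesh \cite{bzsv} attach to $Y$ a graded Hamiltonian $G^\vee$-variety
\[X^\vee=G^\vee\times^{G_Y^\vee}V_Y .\]
Here $V_Y$ is a representation of the dual group $G_Y^\vee\subset G^\vee$ of $Y$. This group is connected and reductive. The cocharacter lattice of its maximal torus $T_Y^\vee$ is the weight lattice of $Y$, and its Weyl group is the little Weyl group $W_Y$.

One calls $Y$ \emph{tempered} if the stabilizer of its open $B$-orbit is $B$. In that case $V_Y=\bS\oplus\fp^*$, where $\fp=\fg^\vee/\fg_Y^\vee$ and $\bS$ is symplectic. The grading has weights $1$ and $2$ on these summands and is trivial on $G^\vee/G_Y^\vee$. If $Y$ is not tempered, then $G_Y^\vee$ commutes with a nontrivial $\on{SL}(2)$, so it lies in a proper Levi subgroup.

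Let $\CO=\BC[\![t]\!]$, and let $\delta$ be the constant sheaf on $Y(\CO)$, viewed as a $G(\CO)$-equivariant sheaf on the loop space of $Y$. The \emph{Plancherel algebra} $\CA$ is defined by
\[\Hom_{G^\vee}(V,\CA)=\Hom^\bullet(V\star\delta,\delta).\]
The derived Satake equivalence provides a map $\xi\colon\fg^\vee\to\CA$ of degree $2$. The local conjecture \cite[Conjecture 7.5.1]{bzsv} describes the whole category of equivariant sheaves on the loop space. We need only what it says about $\delta$.

\begin{conj}\label{local}
There is a $G^\vee$-equivariant isomorphism of algebras $\CA\simeq\BC[X^\vee]$ taking $\xi$ to the moment map. It takes the cohomological grading to the grading of $X^\vee$, up to a twist by a central cocharacter $\eta$ of $G^\vee$.
\end{conj}

Braverman, Finkelberg and Travkin \cite{bft} used loop rotation to pass from the local conjecture to a $\mathbb Z/2$-graded Koszul duality. We use it to pass from the local conjecture to the global one.

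\subsection{The global conjecture}\label{globalsec}
Let $C$ be a smooth connected complex projective curve of genus $g\geq2$. Let $\pi\colon\CM\to\Bun_G$ be the stack of $G$-bundles with a section of the associated $Y$-bundle. The \emph{period sheaf} is $\CP=\pi_!\uC$. Let $\LS$ be the stack of de Rham $G^\vee$-local systems on $C$, and let $\BL_G$ be the geometric Langlands equivalence \cite{glc}. The global conjecture \cite[\S12]{bzsv} expresses $\BL_G(\CP)$ through $X^\vee$. It is the geometric form of the principle that automorphic periods are sums of $L$-values.

Let $E$ be an irreducible local system. This means that the Zariski closure $\Gamma_E$ of its monodromy lies in no proper parabolic subgroup. The skyscraper sheaf at $E$ corresponds to a cuspidal Hecke eigensheaf $\CH_E$, whose period is
\[\Per_Y(E)=\Hom^\bullet(\CP,\CH_E)=H^\bullet(\CM,\pi^!\CH_E).\]
If $\eta\neq1$, the components of $\CM$ are shifted as in \S\ref{glcsec}.

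Let $\Fix(E)$ be the scheme of horizontal sections of the $X^\vee$-bundle associated to $E$; its points are the fixed points of $\Gamma_E$ on $X^\vee$. Suppose that it is finite and nonempty. Then $Y$ is tempered, and each $x\in\Fix(E)$ lies in $G^\vee/G_Y^\vee$, being fixed by the grading. So $x$ is a reduction $E_x$ of $E$ to $G_Y^\vee$.

The tangent space $T_x=\fp\oplus\bS\oplus\fp^*$ gives a symplectic local system, and $H^1(C,T_{x,E})$ has a nondegenerate symmetric form. Let $\BS_x$ be the spinor module of its Clifford algebra. We grade it by letting the three summands act in degrees $1,0,-1$. Up to a power of $t$, its Poincar\'e polynomial is
\begin{equation}\label{poinc}
2^{(g-1)\dim\bS}\,(1+t)^{(2g-2)\dim\fp}.
\end{equation}
At the point $E$ the global conjecture predicts the following.

\begin{conj}\label{global}
If $E$ is irreducible and $\Fix(E)$ is finite, then $\Per_Y(E)\simeq\bigoplus_{x\in\Fix(E)}\BS_x$, up to a shift of each summand.
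\end{conj}

\subsection{What is done in this paper}
We recall the definition of a \emph{wavefront} variety \cite{sv} in \S\ref{wave}. Symmetric varieties are wavefront, and so are all $Y$ with $G_Y^\vee=G^\vee$. Call a $G_Y^\vee$-local system \emph{liftable} if it lifts to the product of the connected center of $G_Y^\vee$ and the simply connected cover of its derived group.

\begin{thm}\label{main}
Let $Y$ be wavefront and satisfy Conjecture \ref{local}. Let $E$ be an irreducible local system such that $\Fix(E)$ is finite.
\begin{enumerate}
\item There are graded vector spaces $M_x$ such that
\[\Per_Y(E)\simeq\bigoplus_{x\in\Fix(E)}\BS_x\otimes M_x .\]
\item If $E_x$ is liftable, then $\dim M_x=1$.
\end{enumerate}
In particular, Conjecture \ref{global} holds if the derived group of $G_Y^\vee$ is simply connected.
\end{thm}

For semisimple groups the finiteness is automatic, and we get a statement about sheaves. Let $\iota\colon\LS_Y^\irr\to\LS^\irr$ be the stack of $G_Y^\vee$-local systems that are irreducible as $G^\vee$-local systems. The liftable ones form a connected component.

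\begin{thm}\label{sheaf}
Let $Y$ be as in Theorem \ref{main}, and let $G$ be semisimple.
\begin{enumerate}
\item $\Fix(E)$ is finite for every irreducible $E$.
\item Over $\LS^\irr$, the cohomology sheaves of $\BL_G(\CP)$ have the form $\iota_*\CG^i$, with $\CG^i$ coherent on $\LS_Y^\irr$.
\item On the liftable component exactly one $\CG^i$ is nonzero. It is a vector bundle, and its endomorphism algebra is the Clifford algebra of the bundle with fibers $H^1(C,\bS_E)$.
\end{enumerate}
\end{thm}

A spinor bundle is unique up to tensoring with a line bundle. If $\bS=\bS^+\oplus(\bS^+)^*$, one choice is $\bigwedge^\bullet H^1(C,\bS^+_E)$, which is the form taken by the $L$-sheaf of \cite{bzsv}. For simply connected $G_Y^\vee$ we also obtain a distinction criterion: a cuspidal eigensheaf has a nonzero $Y$-period if and only if its eigenvalue reduces to $G_Y^\vee$.

\begin{rem}
Like the main theorem of \cite{bft}, both theorems assume the local conjecture. We do not determine the shifts, the line bundle, or $M_x$ for nonliftable $E_x$, and we do not treat twisted cotangent bundles. The wavefront condition is used only in \S\ref{multone}.
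\end{rem}

\subsection{Examples and earlier work}
Conjecture \ref{local} is known in the group case \cite{bf}, for the Rankin--Selberg varieties of $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ \cite{bfgt}, for the Gross--Prasad variety of $\SO(n)\times\SO(n-1)$ \cite{bft1}, and for the linear period \cite{cdmn}. In these cases our theorems are unconditional. For the linear period one should take $G=\on{PGL}(2n)$; passing to it from $\GL(2n)$ imposes the two central equations on $X^\vee$. Then $G_Y^\vee=\on{Sp}(2n)$, and each symplectic reduction of $E$ contributes \eqref{poinc} with $\dim\bS=4n$ and $\dim\fp=2n^2-n-1$.

Geometric periods have so far been computed one variety at a time; see \cite{ly,fw}. The action of a Clifford algebra on them was predicted in \cite{bzsv}. It was constructed by Liu and Wang \cite{lw} in the strongly tempered setting, and by Wang \cite{w} for the diagonal period. Our \S\ref{opsec} follows their use of cohomological correspondences.

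The closest result is due to Chen and Wang \cite{cw}. They prove the global conjecture for the orthogonal Gross--Prasad period over the neutral component of $\LS^\irr$, and local constancy is one of their steps. For that variety their statement is sharper than ours. What is new here is multiplicity one for a general $Y$, with no unfolding or classification. This includes the case $G_Y^\vee\neq G^\vee$, where the period has to detect functorial lifts.

\subsection{Idea of the proof}
There are three steps.

1) Cycles on $C$ with coefficients in $\CA$ act on the period. Loop rotation computes their commutators, and this gives Theorem \ref{main}(1).

2) The moment map acts by the Atiyah class of $\BL_G(\CP)$. It vanishes to second order along $\fg_Y^\vee$, so the spaces $M_x$ have constant dimension in families. This remains true at certain \emph{reducible} local systems, namely those whose monodromy group is a Borel subgroup of $G_Y^\vee$.

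3) At those local systems the period is governed by the constant term of $\CP$. The lowest piece of the constant term has rank one. A quadratic expression for the moment map shows that there are no other lowest weight vectors, and a depth estimate carries the resulting bound from split local systems to nonsplit ones.

The link between Eisenstein series and deformations of reducible local systems goes back to Braverman and Gaitsgory \cite{bg2}. The Hecke modifications in \S\ref{ctsec} are those of Gaitsgory and Nadler \cite{gn}.

\section{Generalities on period sheaves}
From now on we assume Conjecture \ref{local}. All tensor products and fibers are derived, unless applied to individual cohomology groups.

\subsection{The Langlands functor}\label{glcsec}
Let $H_V\colon D(\Bun_G)\to D(\Bun_G\times C)$ be the Hecke functors on $D$-modules. They are normalized so that the trivial representation acts by $\CK\mapsto\CK\boxtimes\uC_C$. We use the following results of \cite{glc}.

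\smallskip
(L1) The functor $\BL_G\colon D(\Bun_G)\to\on{IndCoh}_{\rm Nilp}(\LS)$ is an equivalence. It takes $H_V$ to the tensor product with the universal local system $V_\univ$, compatibly with composition and with the commutativity constraints.

(L2) For a parabolic $P$ with Levi quotient $L$, it takes $\on{Eis}_{P,!}$ to $p_*q^*$, where $\LS_{L^\vee}\xleftarrow{q}\LS_{P^\vee}\xrightarrow{p}\LS$.

\smallskip\noindent
We pass to right adjoints in (L2), and use the isomorphism between the $!$-constant term and the opposite $*$-constant term \cite{dg3}. This gives:

\smallskip
(L3) $\BL_T\circ\CT_!\simeq q_*p^!\circ\BL_G$, for one of the two standard Borel subgroups $B^\vee$.

\smallskip\noindent
Statements (L2) and (L3) hold up to translations of $\Bun_L$ and shifts on its components. Neither these, nor the choice between $P^\vee$ and its opposite, will matter.\footnote{We fix $\omega_C^{1/2}$ to remove the half-twist of \cite{glc}. If necessary, we compose $\BL_G$ with the Chevalley involution and a twist by a central local system, so that (L1) holds for the usual Hecke functors. No twist of local systems then occurs in (L2), since Hecke functors act on Eisenstein series through restriction to $L^\vee$ \cite{bg1}.}

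Let $\Phi\colon D(\Bun_G)\to\QCoh(\LS)$ be $\BL_G$ followed by the natural projection. It has a fully faithful left adjoint. Put $\CF=\Phi(\CP)$, and write $\CF_E$ for its pullback to a family $E$ of local systems. For irreducible $E$ we have $\Per_Y(E)=\CF_E^*$. Since $\BS_x$ is self-dual up to a shift, we may work with $\CF_E$.

Let $Z$ be the connected center of $G^\vee$, with Lie algebra $\fz$. Each $Z$-isotypic part of $\CF$ comes from finitely many components of $\Bun_G$. We shift the isotypic parts of $\CF$ and of $\CA$ by their $\eta$-weights, so that the grading of $\CA$ becomes that of $X^\vee$. Only Koszul signs and parities refer to the original degrees.

\subsection{Loop rotation}\label{loopsec}
By Luna's theorem, $Y=G\times^H\bN$ for a reductive subgroup $H$ and a representation $\bN$. All $B$-stabilizers in $Y$ are connected, by Timashev's lemma \cite[Lemma 3.2.1]{bft}. Every element of $H$ lies in a Borel subgroup of $G$, so $H$ is connected.

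Let $\fL=Y(\CO)/G(\CO)$. Let $\fH$ classify pairs of points of $\fL$ with an identification over the punctured disc. The projection $p\colon\fH\to\fL$ is ind-proper, and
\[\Hom^\bullet(V\star\delta,\delta)=\Hom^\bullet(p_!\IC_V,\uC),\]
which can be computed at a finite jet level. Stratify $\fH$ by the dominant coweights $\lambda$ of $H$. A stratum contributes an even shift of the tensor product of $H^\bullet(BH^\lambda)$ with the dual of a stalk of $\IC_V$. So for irreducible $V$ all degrees have the parity $\epsilon(V)$ of $\IC_V$.

Consequently the loop-equivariant version $\CA_\hbar$ is free over $\BC[\hbar]$, with $\CA_\hbar/\hbar=\CA$. Its product is $ab=a\circ(V\star b)$, and its commutator gives a Poisson bracket on $\CA$.

By \cite{bf}, loop-equivariant Ext's between the sheaves $\IC_V$ are identified monoidally with Hom's between the Harish-Chandra bimodules $U_\hbar(\fg^\vee)\otimes V$. The inclusion $\fg^\vee\subset U_\hbar(\fg^\vee)$ therefore gives $\xi\colon\IC_{\fg^\vee}\to\IC_0[2]$ with
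\begin{equation}\label{bfrel}
\xi\star\mathrm{id}_V-(\mathrm{id}_V\star\xi)\circ\sigma=\pm\hbar\cdot\mathrm{act}_V .
\end{equation}
Here $\sigma$ is the commutativity constraint, and $\mathrm{act}_V\colon\fg^\vee\otimes V\to V$ is the action. Applying this to $\delta$, we see that $\xi\colon\fg^\vee\to\CA_\hbar$ is a quantum moment map.

\subsection{Operators attached to cycles}\label{opsec}
A map $a\colon V\to\CA_\hbar$ of degree $d$ is a morphism $p_!\IC_V\to\uC[d]$ that is equivariant for changes of the coordinate $t$. So it can be pulled back to $\CM\times C$.

The complex $H_V(\CP)$ is the $!$-direct image of $\IC_V$ from the stack of Hecke modifications with a section of $Y$ on the first bundle. Restrict to the closed substack where the section is also regular on the second bundle, and apply $a$. We get a morphism
\[a_C\colon H_V(\CP)\to\CP\boxtimes\uC_C[d].\]
Under this construction $\hbar$ goes to $\pm c_1(C)$.

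Let $E$ be a family of local systems over a connective commutative dg algebra $\Lambda$. Put $C_\bullet(V_E)=R\Gamma_{\rm dR}(C,V_E)[2]$. This is a connective complex; denote its homology by $H_i(V_E)$. Fix a point $c\in C$. Then $H_0(V_E)$ is a quotient of the fiber $V_{E,c}$.

Applying $\Phi$ to the morphisms $a_C$ gives a morphism $C_\bullet(\CA_{\hbar,E})\otimes\CF_E\to\CF_E$. So a class $\gamma\in H_i(\CA_{\hbar,E})$ of degree $d$ in $\CA_\hbar$ defines an operator
\[O(\gamma)\in\Ext_\Lambda^{d-i}(\CF_E,\CF_E).\]
These operators commute with base change in $\Lambda$, and they are equivariant for automorphisms of $E$. We give $O(\gamma)$ the parity of $i$.\footnote{The identities below hold in $\Ext^\bullet_\Lambda(\CF_E,\CF_E)$ up to Koszul signs coming from $d$. On cohomology these signs disappear if one multiplies $O(\gamma)$ on $H^n$ by $(-1)^{in+i(i-1)/2}$.}

\begin{lem}\label{ops}
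\begin{enumerate}
\item We have $O(\hbar\gamma)=\pm O(c_1(C)\cap\gamma)$. In particular, for $i\le1$ the operator $O(\gamma)$ depends only on the image of $\gamma$ in $H_i(\CA_E)$.
\item Let $\gamma\in H_i(\CA_{\hbar,E}^{\otimes m})$. The operator of its image under multiplication is obtained from the diagonal class $\Delta_*\gamma\in H_i(C_\bullet(\CA_{\hbar,E})^{\otimes m})$ by composing the operators of the $m$ factors.
\item Let $\gamma,\gamma'$ have dimensions at most $1$. The supercommutator $[O(\gamma),O(\gamma')]$ is a linear function of the intersection class $\gamma\cap\gamma'$, which has coefficients in $(\CA\otimes\CA)_E$. If this class is the value at $c$ of a horizontal section $s$, then the supercommutator is $\pm O(\{s\}_c)$, where $\{s\}$ is the image of $s$ under the Poisson bracket.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. Take $a\colon V\to\CA_\hbar$ and $b\colon V'\to\CA_\hbar$ of degrees $d,d'$, and consider the morphism
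\[a_C\circ H_V(b_C)\colon H_VH_{V'}\CP\to\CP\boxtimes\uC_{C^2}[d+d'].\]
Its restriction to the diagonal is $(ab)_C$, since both are given by composing the same two cohomological correspondences. The same holds for $m$ factors. With (L1), this proves (2).

Off the diagonal the two modifications are independent, so this morphism agrees there with $b_C\circ H_{V'}(a_C)\circ\sigma$. There is no sign: the Koszul sign $(-1)^{dd'}$ cancels the sign $(-1)^{\epsilon(V)\epsilon(V')}$ in the commutativity constraint of \cite{mv}. Hence the difference of the two morphisms factors through $\CP\boxtimes\Delta_*\Delta^!\uC[d+d']$. So it is the direct image of a morphism
\[e\colon H_{V\otimes V'}\CP\to\CP\boxtimes\uC_C[d+d'-2].\]
Thus the supercommutator is the operator defined by $e$ on $\gamma\cap\gamma'$.

Now restrict the difference to the diagonal. We get
\[c_1(C)\,e=\pm(ab-ba)_C=\pm c_1(C)\{a,b\}_C .\]
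Evaluate this on the $2$-cycle $[C]\otimes s$, and divide by $2g-2\neq0$. This proves (3).
\end{proof}

We call the operators of $0$-cycles \emph{point operators}. They commute with each other and with the operators of $1$-cycles. By (2) they define an algebra homomorphism on $\CA_{E,c}$, which factors through $H_0(\CA_E)$. An algebra homomorphism with this property is the same as a horizontal section of the $X^\vee$-bundle. So the point operators define an action of $\BC[\Fix(E)]$ on $\CF_E$.

\subsection{The moment map and the Atiyah class}
Let $S$ be a smooth affine scheme and $v$ a vector field on it. A complex $\CE$ on $S$ has an Atiyah class $\on{at}_v(\CE)\in\Ext^1(\CE,\CE)$. If this class vanishes, then $v$ lifts to a derivation of each cohomology sheaf of $\CE$.

\begin{lem}\label{atiyah}
\begin{enumerate}
\item Let $E$ be a family over $S$ with $H^0(C,\fg^\vee_E)=\fz$ at every point. Let $\kappa\in H_1(\fg^\vee_E)$ be the Kodaira--Spencer class of $v$. Then $O(\xi\kappa)=\pm\on{at}_v(\CF_E)$.
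\item Let $E$ be a $T^\vee$-local system over $\BC$ whose automorphism group as a $G^\vee$-local system is $T^\vee$, and let $h\in\ft^\vee$. Then $O([C]\otimes\xi h)$ acts on the weight $\theta$ part of $\CF_E$ by $\pm\langle h,\theta\rangle+\mathrm{const}$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $\xi$ lives on the affine Grassmannian, so it gives a transformation $H_{\fg^\vee}\to\on{Id}\boxtimes\uC_C[2]$ on all of $D(\Bun_G)$. Transport it by $\Phi$ and its left adjoint. For $\gamma\in H_i(\fg^\vee_E)$ we get operators $\alpha_\CE(\gamma)$ on $\CE_E$, natural in $\CE\in\QCoh(\LS)$, with $\alpha_\CF(\gamma)=O(\xi\gamma)$. We claim that
\begin{equation}\label{leibniz}
\alpha_{\CE\otimes V_\univ}(\gamma)=\alpha_\CE(\gamma)\otimes1\pm1\otimes\gamma_V ,
\end{equation}
where $\gamma_V$ is the image of $\gamma$ in $\Ext^{2-i}(V_E,V_E)$.

Indeed, $\xi\circ H_V$ and $H_V(\xi)\circ\sigma$ come from morphisms of Satake sheaves over $C^2$ that agree off the diagonal. As above, their difference is the direct image of a morphism $\IC_{\fg^\vee\otimes V}\to\IC_V$ of degree $0$, that is, of a $G^\vee$-map $e$. Restricting to the diagonal and using \eqref{bfrel}, we get $c_1(C)e=\pm c_1(C)\,\mathrm{act}_V$. Taking cohomology along the affine Grassmannian gives $e=\pm\mathrm{act}_V$, which is \eqref{leibniz}.

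In the setting of (2), the functor $\CE\mapsto(\CE_E)^\theta$ has as its kernel a simple sheaf on the residual gerbe of $E$. Its endomorphisms of degree $0$ are therefore scalars. By \eqref{leibniz}, the scalar changes by $\pm\langle h,\theta'\rangle$ when $\theta$ is replaced by $\theta+\theta'$. This proves (2).

In the setting of (1), the Atiyah class also satisfies the Leibniz rule, and $\on{at}_v(V_E)=\kappa_V$. So $\beta=\alpha(\kappa)\mp\on{at}_v$ is a degree $1$ endomorphism of the functor $\CE\mapsto\CE_E$ which commutes with tensoring by every $V_\univ$. We show that $\beta=0$.

The kernel of this functor is the structure sheaf of the graph of $S\to\LS$. Hence $\beta$ amounts to a morphism $b\colon\CR\to\CO_S[1]$, where $\CR$ is the ring of functions on the derived automorphism group scheme of $E$. Matrix coefficients of the universal automorphism give a map $C_\bullet(\BC[G^\vee]_E)\to\CR$, which is surjective on $H_0$. Commutation with all $V_\univ$ says that
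\[b(m\phi)=m(1)\,b(\phi)\]
for $m$ in the source of this map and $\phi$ in $\CR$.

By assumption, $Z\times S$ is open and closed in the automorphism scheme. Taking $m$ to be its idempotent, we see that $b$ factors through the corresponding summand $\CR^\circ$. The homology of $\CR^\circ$ is projective over $\CO_S$, so $b$ is determined by its effect on
\[H_1(\CR^\circ)=\BC[Z]\otimes H_1((\fg^\vee)^*_E).\]
This module is generated over $\BC[Z]$ by $1$-cycles $m$ with coefficients in the augmentation ideal of $\BC[G^\vee]$. For those $m(1)=0$, so $b=0$.
\end{proof}

\section{Clifford modules and local constancy}

\subsection{Proof of Theorem \ref{main}(1)}\label{cliffsec}
The group $\Gamma_E$ is reductive, so the finite scheme $\Fix(E)$ is smooth, hence reduced. The point operators give a decomposition $\CF_E=\bigoplus_x\CF_{E,x}$. If $\Fix(E)$ is empty, then $\CF_E=0$ and we are done.

Otherwise we may take $x$ to be the base point of $G^\vee/G_Y^\vee$. Then $\Gamma_E\subset G_Y^\vee$ and $T_x^{\Gamma_E}=0$. So in the rest of the paper we may and do assume:
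\begin{equation}\label{standing}
Y\text{ is tempered},\qquad G_Y^\vee\text{ lies in no proper parabolic},\qquad T_x^{G_Y^\vee}=0 .
\end{equation}

Let $\fm\subset\CA$ be the maximal ideal of $x$. Choose a graded $G_Y^\vee$-equivariant splitting $T_x^*\to\fm$. We check that the bracket of \S\ref{loopsec} agrees at $x$, up to sign, with the inverse of the symplectic form $\omega$. Both structures have the moment map $\xi$. Linearize the moment map equation for $y\in\fg_Y^\vee$ at $x$. It says that the bracket takes $\omega(yu,\cdot)$ to $\pm yu$ for all $u\in T_x$. The vectors $yu$ span $T_x$ by \eqref{standing}, as required.

Since $E$ is semisimple, every $0$-cycle is the value of a horizontal section. By Lemma \ref{ops}(3), the operators of $H_1(T_{x,E}^*)$ satisfy on $\CF_{E,x}$ the Clifford relations of the intersection form. This form is nondegenerate, on a space of even dimension $(2g-2)\dim X^\vee$. So its Clifford algebra is $\on{End}(\BS_x)$, and $\CF_{E,x}$ is the tensor product of $\BS_x$ with a graded vector space. \qed

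\subsection{Finiteness}
The algebra $\sB=H^\bullet(BG)=\BC[u_1,\dots,u_l]$ acts on $D(\Bun_G)$ through the fiber of the universal bundle at a point $c'\ne c$. Thus $\CF$ is a dg module over $\sB$.

\begin{prop}\label{finite}
There is an open substack $U\subset\LS$ with the following properties.
\begin{enumerate}
\item $U$ contains every $E$ that is irreducible, and every $E$ for which $\Gamma_E$ is a Borel subgroup of $G_Y^\vee$. On $U$ we have $H^0(C,\fg^\vee_E)=\fz$.
\item Each $Z$-isotypic part of $\CF\otimes_\sB\BC$ is perfect on $U$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ft'_H$ be the real span of the cocharacters of a maximal torus of $H$ that lie in $[G,G]$. Consider the weights $\beta$ of this torus in $\fg\oplus\bN$. Their kernels cut $\ft'_H$ into strictly convex cones. Choose cocharacters $\nu_1,\dots,\nu_m$ generating the edges of these cones.

Let $\LS^{\rm bad}$ consist of the local systems that reduce to one of the proper parabolics $P^\vee$ defined by $\pm\nu_j$, with trivial induced rank one local system $\nu_j(E)$. It is closed, since $\LS_{P^\vee}\to\LS$ is proper. Let $U$ be the open part of its complement where $H^0(C,\fg^\vee_E)=\fz$.

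A vector fixed by a Borel subgroup of $G_Y^\vee$ is fixed by $G_Y^\vee$. For $E\in\LS^{\rm bad}$, the group $\Gamma_E$ fixes an extremal vector whose line has a proper parabolic as stabilizer. So (1) follows from \eqref{standing}.

Fix a component of $\Bun_G$. The part of $\CM$ over it is stratified by the Harder--Narasimhan type $\lambda$ of the underlying $H$-bundle. Each stratum $\CM^\lambda$ is of finite type. The types form a discrete set in a fixed translate $\lambda_0+\ft'_H$. Write $\lambda-\lambda_0$ as a nonnegative combination of the edges of one cone. For all but finitely many $\lambda$, some edge $\nu$ has a coefficient so large that
\begin{equation}\label{deep}
\pm\langle\beta,\nu\rangle>0\ \Longrightarrow\ \pm\langle\beta,\lambda\rangle>2g\qquad\text{for all }\beta .
\end{equation}
We claim that such a stratum contributes nothing over $U$.

Let $P\supset L$ be the parabolic and Levi subgroups of $G$ defined by $\nu$. By \eqref{deep}, an $H$-bundle of type $\lambda$ has a canonical reduction to $H\cap P$. Moreover, the bundles associated with the $\nu$-negative part of $\bN$ have no sections. Those associated with the $\nu$-positive parts of $\fg$, $\fg/\mathfrak h$ and $\bN$ have no $H^1$.

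Let $\CM_\nu^\lambda$ classify $H^\nu$-bundles of type $\lambda$ with a section of the associated $\bN^\nu$-bundle. These vanishing statements show that
\[\CM^\lambda\to\Bun_P\times_{\Bun_L}\CM_\nu^\lambda\]
is an iterated fibration in affine spaces. So the contribution of $\CM^\lambda$ to $\CP$ is a shift of $\on{Eis}_{P,!}(\CK)$, where $\CK$ is the $!$-direct image of $\uC$ from $\CM^\lambda_\nu$ to $\Bun_L$.

The cocharacter $\nu$ is central in $H^\nu$ and acts trivially on $\bN^\nu$. So twisting by $\nu(\CO(y))$, for $y\in C$, permutes the stacks $\CM_\nu^\lambda$. Hence $H_\nu(\CK)\simeq\CK'\boxtimes\uC_C$ for some $\CK'$, and
\[\BL_L(\CK)\otimes\nu(E_\univ)\simeq\BL_L(\CK')\boxtimes\uC_C .\]
On the right, the restriction map from de Rham cohomology of $C$ to the fiber at $c$ is split surjective. On the left, this map vanishes locally wherever $\nu(E)$ is nontrivial, because the cohomology of $\nu(E)$ is then a vector bundle in degree $1$. So $\BL_L(\CK)$ is supported where $\nu(E)$ is trivial. The claim now follows from (L2).

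Thus over $U$ we may replace $\CM$ by an open substack $\CM'$ of finite type. Tensoring over $\sB$ with $\BC$ amounts, up to a shift, to replacing $\CM'$ by the $G$-torsor of trivializations at $c'$. The total space of this torsor has unipotent stabilizers, so its constant sheaf is compact \cite{dg1}. The $!$-direct image of that sheaf to $\Bun_G$ is compact too. By (L1), its transform is coherent with nilpotent singular support. It is perfect on $U$, since $\fz$ contains no nonzero nilpotent elements.
\end{proof}

\subsection{Local constancy}
Call a $G_Y^\vee$-local system $E$ \emph{good} if it lies in $U$ and $H^0(C,T_{x,E})=0$. This is an open condition. It holds for the local systems $E_x$ of Theorem \ref{main}. By \eqref{standing} it also holds if $\Gamma_E$ is a Borel subgroup of $G_Y^\vee$.

Let $E$ be a family of good local systems over a smooth affine scheme $S$. The scheme $\Fix(E)\to S$ is unramified along its tautological section $x$. So this section is open and closed. Its idempotent $e_x$ cuts out a summand $\CF_{E,x}$ of $\CF_E$, on which $H_0(\fm_E)$ acts by zero.

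\begin{prop}\label{constant}
The total cohomology of each $Z$-isotypic part of $\CF_{E,x}$ is a vector bundle of finite rank on $S$.
\end{prop}

\begin{proof}
Fix an isotypic part. We first prove finite generation. The endomorphism $e_x$ is $\sB$-linear, since Hecke functors at $c$ commute with the action of $\sB$ at $c'$. So $\CF_{E,x}=\CF_E[e_x^{-1}]$ is a $\sB$-module. The cohomology of $\CF_{E,x}\otimes_\sB\BC$ is a direct summand of that of $\CF_E\otimes_\sB\BC$. It is finitely generated by Proposition \ref{finite}.

Each $u_i$ acts as the point operator of an invariant element of $\CA$ of positive degree. Such an element lies in $\fm$, so $u_i$ acts by zero on $\CF_{E,x}$. It then acts nilpotently on the cohomology of every partial Koszul complex. Now suppose that $u$ is nilpotent on $H^\bullet(\CE)$, and that its cone has finitely generated cohomology. Then $H^\bullet(\CE)/u$ is finitely generated, and hence so is $H^\bullet(\CE)$. Applying this $l$ times shows that $H^\bullet(\CF_{E,x})$ is finitely generated.

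Next let $v$ be a vector field on $S$. Its Kodaira--Spencer class $\kappa$ lies in $H_1(\fg^\vee_{Y,E})$. We have $\xi(\fg_Y^\vee)\subset\fm^2$, since the moment map and the vector fields of $\fg_Y^\vee$ vanish at $x$. As $G_Y^\vee$ is reductive, there is a $G_Y^\vee$-invariant $f\in\CA$ with $f(x)=1$ and $f\fm\subset T_x^*\cdot\CA$. Then $f\xi\colon\fg_Y^\vee\to\CA$ lifts equivariantly to $T_x^*\otimes\fm$.

The complex $C_\bullet(T^*_{x,E})$ is a vector bundle in homological degree $1$. By Lemma \ref{ops}(2), $O(f\xi\kappa)$ is therefore a sum of terms $O(\gamma)O(\gamma')$ with $\gamma'\in H_0(\fm_E)$. So it vanishes on $\CF_{E,x}$.

Apply the same lemma to the product of $f$ and $\xi\kappa$. One K\"unneth term gives $O(\xi\kappa)$ on $\CF_{E,x}$, and the other again involves $H_0(\fm_E)$. Hence $O(\xi\kappa)$ vanishes on $\CF_{E,x}$.

By Lemma \ref{atiyah}(1), every vector field lifts to the coherent sheaf $H^\bullet(\CF_{E,x})$. Its Fitting ideals are then stable under all vector fields, so it is locally free.
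\end{proof}

The representation variety of $\pi_1(C)$ in a simply connected semisimple group is irreducible \cite{li}. So is the corresponding framed de Rham space, which is analytically isomorphic to it \cite{si}. Thus the good liftable local systems are all members of one family over a smooth connected base. By Proposition \ref{constant}, \emph{the graded dimension of $\CF_{E,x}$ is the same for all of them}. It remains to compute it at one convenient point.

\section{Multiplicity one}\label{multone}

\subsection{The wavefront condition}\label{wave}
Since $Y$ is tempered, its open $B$-orbit is $Y^\circ=B/T_1$ for a subtorus $T_1\subset T$, and $T_Y^\vee$ is dual to $T/T_1$. Put $r=\dim T_1$. Choose a splitting $T^\vee=T_Y^\vee\times T'$. The characters of $T^\vee$ that are trivial on $T_Y^\vee$ form the lattice $X_*(T_1)$.

Choose a $B$-eigenfunction $f\in\BC[Y]$ whose zero set is $Y\setminus Y^\circ$. Its weight $h$ is a cocharacter of $T_Y^\vee$. It is regular and dominant, because the stabilizer of the line $\BC f$ preserves $Y^\circ$. Multiplying $f$ by other eigenfunctions, we arrange that $\langle h,\theta\rangle\ne0$ for all nonzero weights $\theta$ of $T_Y^\vee$ in $T_x$.

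Let $\fa$ be the real span of the weight lattice of $Y$, and fix a $W$-invariant scalar product. The variety $Y$ is \emph{wavefront} if the orthogonal projection of the dominant chamber to $\fa$ is a fundamental domain for $W_Y$.

\begin{lem}\label{wavelem}
\begin{enumerate}
\item The fixed locus of $T_Y^\vee$ in $G^\vee/G_Y^\vee$ is $T^\vee x\simeq T'$.
\item Every $B$-orbit $\BO\ne Y^\circ$ has a point fixed by a cocharacter $\nu$ of $T$ with $\nu\notin X_*(T_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that any $w\in W$ preserving $\fa$ lies in $W_Y$. After multiplying $w$ by an element of $W_Y$, we may assume that $wh$ is the projection of a dominant vector $h'$. Then
\[|h|^2=(wh,h')\le(h,h')=(h,wh).\]
So $wh=h$, and $w=1$.

The centralizer of $T_Y^\vee$ is $T^\vee$, so its normalizer is generated by $T^\vee$ and elements of $G_Y^\vee$. This proves (1).

For (2) we use Knop's theorem \cite{kn}. No $B$-orbit has larger rank than $Y^\circ$. The group $W$ acts transitively on the orbits of maximal rank, compatibly with their weight lattices, and the stabilizer of $Y^\circ$ is $W_Y$. If (2) fails for $\BO$, then the weights of $\BO$ span a space containing $\fa$, and hence equal to $\fa$. So $\BO=w\cdot Y^\circ$ with $w\fa=\fa$, and $\BO=Y^\circ$.
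\end{proof}

\subsection{The constant term}\label{ctsec}
Fix a $T_Y^\vee$-local system $\chi$ with Zariski dense monodromy. Consider the space of $T'$-local systems trivialized at $c$. It is the product of a smooth variety of dimension $2gr$ with $\Spec\bigwedge(\varepsilon_1,\dots,\varepsilon_r)$, where $\deg\varepsilon_i=-1$. Let $\Lambda$ be its local ring at the trivial local system. Multiplying the universal family by $\chi$ gives a $T^\vee$-local system $\tilde\chi$ over $\Lambda$.

If $\theta\notin X_*(T_1)$, then $C_\bullet(\tilde\chi^\theta)$ is free of rank $2g-2$ and sits in homological degree $1$. This applies to every root of $G^\vee$. Hence
\[\CN=\LS_{B^\vee}\times_{\LS_{T^\vee}}\Spec\Lambda\]
is an iterated affine bundle over $\Spec\Lambda$, and $\BC[\CN]\simeq\Lambda\otimes R$ equivariantly for $T^\vee$. Here $R$ is a polynomial ring in $n=(2g-2)\dim[B^\vee,B^\vee]$ variables, whose weights are roots of one sign.

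Replacing $h$ by $-h$ if necessary, we assume that these weights are positive on $h$. We call $\langle h,\theta\rangle$ the \emph{level} of a weight $\theta$. Put
\[K=\Gamma(\CN,\CF),\qquad \bar K=K\otimes_R\BC=\CF_{\tilde\chi}.\]
Both are graded by the weights of $T^\vee$.

\begin{prop}\label{ct}
Each weight space $K^\theta$ is bounded above, with finitely generated cohomology groups over $H^0(\Lambda)$. After a twist by a character of $T^\vee$, the following holds. There is nothing in negative levels. In level $0$, the space $H^\bullet(K^\theta)$ is one-dimensional if $\theta\in X_*(T_1)$, and is zero otherwise.
\end{prop}

\begin{proof}
The map $\LS_{B^\vee}\to\LS$ is quasi-smooth along $\CN$. There its $!$-pullback and $*$-pullback differ by a shifted line bundle. So by (L3), $K$ is the restriction of $\BL_T(\CT_!\CP)$ to $\Spec\Lambda$, up to shifts and a character. The weights correspond to the components of $\Bun_T$.

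By base change, $\CT_!\CP$ is the $!$-direct image of $\uC$ from the stack $\CZ$ of $B$-bundles with a section of the associated $Y$-bundle. Over each component of $\Bun_T$ this stack is of finite type. So the direct image is bounded above with holonomic cohomology, which gives the first assertion. Up to a shift, the fiber of $K^\theta$ at the closed point of $\Lambda$ is $H_c^\bullet(\CZ^\theta,\CL_\chi)$. Here $\CL_\chi$ is the rank one local system on $\Bun_T$ given by class field theory.

Stratify $\CZ$ by the $B$-orbit $\BO$ that contains the generic point of the section. We claim that the strata with $\BO\neq Y^\circ$ contribute nothing. By Nakayama's lemma it suffices to check this at the closed point of $\Lambda$.

Choose a $B$-eigenfunction on $\overline\BO$ that vanishes exactly on $\overline\BO\setminus\BO$. Its divisor maps the stratum to the space of effective divisors on $C$. It is enough to treat the fiber $\CZ_D$ over a divisor $D$.

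Outside $D$, a point of $\CZ_D$ gives a reduction of the bundle to the connected solvable stabilizer $B_y$ of a point $y\in\BO$. Take $y$ and $\nu$ as in Lemma \ref{wavelem}(2). Consider the modifications of this $B_y$-bundle at a point of $C\setminus D$ that lie in the double coset $B_y(\CO)t^\nu B_y(\CO)$. They form a correspondence whose two projections to $\CZ_D\times(C\setminus D)$ are fibrations in affine spaces. The two pullbacks of $\CL_\chi$ differ by $\chi^{\pm\nu}$. So on $C\setminus D$ we have, up to a shift,
\[H_c^\bullet(\CZ_D^\theta,\CL_\chi)\otimes\uC\simeq H_c^\bullet(\CZ_D^{\theta\pm\nu},\CL_\chi)\otimes\chi^{\pm\nu}.\]
As $\chi^\nu$ is nontrivial, both sides vanish. This proves the claim.

A $B$-bundle determines a line subbundle $\ell$ in the vector bundle associated with the $G$-span of $f$. On the open stratum, the section gives a nonzero map $\ell\to\CO_C$. Hence $\deg\ell\le0$, with equality exactly when the section lies everywhere in $Y^\circ$. The locus of equality is $\Bun_{T_1}$. The transform of the constant sheaf on one of its components restricts to the residue field of $\Lambda$, up to a shift.

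The level is $\pm\deg\ell$ plus a constant, and it remains to see that the sign is negative. The object $\BL_G^{-1}(\CO_{\LS})$ is compact, so it is a $!$-extension from a quasi-compact open substack \cite{dg2}. Its constant term therefore vanishes for $\deg\ell\gg0$. For this object the analogue of $K$ is $\Lambda\otimes R$, whose levels are unbounded above. So the sign is negative. (If $R=\BC$, we choose the sign of $h$ to make it so.)
\end{proof}

\subsection{Lowest weight vectors}
Put $B_Y^\vee=B^\vee\cap G_Y^\vee$. This is a Borel subgroup of $G_Y^\vee$, since $h$ is regular. Set
\[n_Y=(2g-2)\dim[B_Y^\vee,B_Y^\vee],\qquad a=n-n_Y .\]
Then
\begin{equation}\label{dimp}
(2g-2)\dim\fp=2a+(2g-2)r .
\end{equation}

By Lemma \ref{wavelem}(1), the fixed locus of $T_Y^\vee$ in $X^\vee$ is $F=T'\times V_Y^{T_Y^\vee}$. Its ideal $J\subset\CA$ is generated by the weight vectors with weights outside $X_*(T_1)$. Their point operators vanish on $\bar K$. So the degree $0$ part of $\CA$ acts on $\bar K$ through $\BC[T']$.

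By Proposition \ref{ct}, the cohomology of the level $0$ part $\bar K_0=K_0$ is free of rank one over $\BC[T']$. We shift degrees so that it lies in degree $0$.

\begin{prop}\label{split}
The cohomology of $\bar K$ lies in degrees $[-a,a]$, and is killed by the maximal ideal of $H^0(\Lambda)$. The $\BC[T']$-module $H^a(\bar K)$ is free of rank at most $2^{(g-1)\dim\bS}$.
\end{prop}

\begin{proof}
The conormal bundle $J/J^2$ is equivariant for $T^\vee$ and for the grading. So it has a basis over $\BC[F]$ given by homogeneous $T'$-invariant weight vectors $w_i\in J$. Their weights $\theta_i$ are the nonzero weights of $T_Y^\vee$ in $T_x^*$. Put
\[\sW=\bigoplus_{\langle h,\theta_i\rangle<0}H_1(\chi^{\theta_i})\otimes w_i .\]
The operators of $\sW$ lower the level. They anticommute by Lemma \ref{ops}(3), because $H_0(\chi^{\theta_i+\theta_j})=0$. The parts of $\sW$ acting in degrees $-1$ and $1$ both have dimension $a$. The part acting in degree $0$ has dimension at most $(g-1)\dim\bS$.

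We claim that \emph{the common kernel of $\sW$ in $H^\bullet(\bar K)$ is $H^\bullet(\bar K_0)$}.

The Hamiltonian vector field of $\xi h$ vanishes along $F$, and $\xi h$ vanishes at $x$. Since $F$ is connected, $\xi h\in J^2$. This function is also $T^\vee$-invariant. Choosing homogeneous lifts to $\CA_\hbar$, we can therefore write
\[\xi h=\sum f_{ij}w_iw_j+j_3+\hbar f_0 .\]
The sum runs over the pairs with $\theta_i+\theta_j=0$ and $\langle h,\theta_j\rangle<0$. The elements $f_{ij}$ and $f_0$ are $T^\vee$-invariant, and $f_0$ has degree $0$. The element $j_3$ is a sum of products, each having three factors with weights outside $X_*(T_1)$.

Apply Lemma \ref{ops} to the $2$-cycle $[C]\otimes\xi h$. The term $j_3$ contributes zero, since three such factors force homological degree at least $3$. In the term $f_{ij}w_iw_j$, the only K\"unneth component is $H_0\otimes H_1\otimes H_1$. So its operator begins by applying an element of $\sW$. The term $\hbar f_0$ acts by a scalar $k_0$, because a $T^\vee$-invariant function on $T'$ is constant. Thus $O([C]\otimes\xi h)$ acts on the common kernel of $\sW$ by $k_0$.

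Suppose the common kernel has a nonzero vector of weight $\theta$. Then $O([C]\otimes\xi h)-k_0$ is not invertible on $\bar K^\theta$. By Nakayama's lemma it is not invertible on the fiber at the closed point of $\Lambda$. Lemma \ref{atiyah}(2) then determines $\langle h,\theta\rangle$ in terms of $k_0$. So the common kernel lies in a single level. It contains $H^\bullet(\bar K_0)\ne0$, since there are no negative levels. This proves the claim.

Now consider the map
\[H^\bullet(\bar K)\to\Hom\Big(\bigwedge\nolimits^\bullet\sW,\ H^\bullet(\bar K_0)\Big),\qquad m\mapsto\big(w\mapsto\text{level $0$ part of }wm\big).\]
Its kernel is a $\bigwedge^\bullet\sW$-submodule. If it were nonzero, it would contain a nonzero vector killed by $\sW$, which the claim excludes. So the map is injective. It preserves degrees, and is linear over $H^0(\Lambda)$ and $\BC[T']$. A $T'$-equivariant $\BC[T']$-module is free, so all the assertions follow.
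\end{proof}

\subsection{Nonsplit local systems}
Each level of $K$ has a finite filtration whose pieces are tensor products of levels of $R$ and of $\bar K$. So $H^\bullet(K)$ lies in degrees $[-a,a]$, and is supported on the closed fiber $\CN_0=\Spec R$ of $\CN$.

Let $\CN_Y\subset\CN_0$ be the analogous affine space for $B_Y^\vee$; it has dimension $n_Y$. Let $\fF$ be the scheme of pairs consisting of a point of $\CN$ and a horizontal section of the associated $G^\vee/G_Y^\vee$-bundle. The point operators make $H^\bullet(K)$ a module over $\BC[\fF]$.

The monodromy group of a point of $\CN_0$ contains a $B^\vee$-conjugate of $T_Y^\vee$. By Lemma \ref{wavelem}(1), its fixed points lie in $B^\vee x$, so they are reductions to $B_Y^\vee$. Hence the reduced part of $\fF$ over $\CN_0$ is $T'\times\CN_Y$. It maps to $\CN_0$ by the action of $T'$.

Let $z$ be the generic point of $T'\times\CN_Y$. A general point of $\CN_Y$ has a nonzero extension class for each simple root, so its monodromy group is $B_Y^\vee$. Thus $z$ is a good local system. It is liftable, because $\chi$ is.

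\begin{prop}\label{generic}
The cohomology of $\CF_{z,x}$ is nonzero and lies in degrees $[-a-(2g-2)r,\ a]$. In degree $a$ it has dimension at most $2^{(g-1)\dim\bS}$.
\end{prop}

\begin{proof}
\emph{Step 1: the top degree.} We have $H^a(K)\otimes_R\BC=H^a(\bar K)$. By Proposition \ref{split} and the graded Nakayama lemma, $H^a(K)$ is generated over $\BC[\fF]$ by at most $2^{(g-1)\dim\bS}$ elements. The top cohomology of $\CF_{z,x}$ is the fiber of this module at $z$. This proves the upper bounds.

\emph{Step 2: depth.} Let $f_1,\dots,f_{n_Y}\in R$ be homogeneous of positive level, with $0$ as their only common zero on $\CN_Y$. Since weighted projective spaces are proper, the same holds on $t\CN_Y$ for all $t$ in an open subset $\{\phi\ne0\}$ of $T'$ containing $1$. Lift $\phi$ to a $T_Y^\vee$-invariant element of $\CA$ of degree $0$. It acts on $K$ as a point operator of level $0$, using an equivariant trivialization of the $B^\vee$-bundle at $c$. Put
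\[K'=K[\phi^{-1}],\qquad K''=K'\otimes_R\on{Koszul}(f_1,\dots,f_{n_Y}).\]

The cohomology of $K''$ is supported at $0\in\CN_0$. For a bounded complex with this property, applying $\otimes_R\BC$ lowers the bottom cohomological degree by exactly $n$. On the other hand, $K''\otimes_R\BC$ is a sum of shifts of $\bar K[\phi^{-1}]$. It lies in degrees at least $-a-n_Y=-n$. Hence
\begin{equation}\label{depth}
H^{j}(K'')=0\qquad\text{for }j<0 .
\end{equation}
By the graded Nakayama lemma, passing to the cone of an element of positive level never kills a nonzero cohomology group. So $H^j(K')=0$ for $j<0$.

\emph{Step 3: nonvanishing.} Let $\zeta\in\CN_0$ be the image of $z$. Suppose that the localization $K_\zeta$ is zero. Take a nonzero weight vector $m\in H^0(K_0)$. It is killed by some weight vector $f_1\in R$ that does not vanish at $\zeta$. This $f_1$ has positive level, and is not identically zero on $\CN_Y$. Extend it to a sequence as in Step 2.

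The vector $m$ remains nonzero in $H^0(K')$, as $H^0(K_0)$ is free over $\BC[T']$. So the cone of $f_1$ on $K'$ has cohomology in degree $-1$, and hence so does $K''$. This contradicts \eqref{depth}. Thus $K_\zeta\neq0$.

\emph{Step 4: the bottom degree.} Since $z$ is good, $\fF\to\CN$ is unramified at $z$. Hence the closure of $\zeta$ has dimension $r+n_Y$, and $z$ is the only point of $\fF$ over $\zeta$. The local ring of $\CN$ at $\zeta$ is $Q\otimes\bigwedge(\varepsilon_1,\dots,\varepsilon_r)$, where $Q$ is regular of dimension
\[e=2gr+n-(r+n_Y)=a+(2g-1)r .\]
The cohomology of $K_\zeta$ is supported at the closed point of $Q$. By Steps 2 and 3 it is nonzero and lies in nonnegative degrees. So $K_\zeta\otimes_Qk(\zeta)$ is nonzero and lies in degrees at least $-e$.

Tensoring further with $\BC$ over $\bigwedge(\varepsilon_1,\dots,\varepsilon_r)$ gives $\CF_{z,x}$, regarded as a complex over $k(\zeta)$. This complex is bounded in each $Z$-isotypic part, by Proposition \ref{constant}. In a minimal resolution over the exterior algebra, a generator of lowest degree multiplied by $\varepsilon_1\cdots\varepsilon_r$ is a nonzero cohomology class. So this last step raises the bottom degree by $r$. Therefore $\CF_{z,x}$ is nonzero and lies in degrees at least $-e+r=-a-(2g-2)r$.
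\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
Let $E_x$ be liftable. By Proposition \ref{constant} and the remark after it, $\CF_{E,x}$ has the same graded dimension as $\CF_{z,x}$. By \S\ref{cliffsec} it has the form $\BS_x\otimes M$, where $M$ is dual to $M_x$ up to a shift.

By Proposition \ref{generic} and \eqref{dimp}, its cohomology is nonzero and lies in an interval of length $(2g-2)\dim\fp$ that ends at $a$. By \eqref{poinc}, the module $\BS_x$ alone fills an interval of this length. So $M$ is nonzero and lies in one degree. The part of $\CF_{E,x}$ of degree $a$ then has dimension $2^{(g-1)\dim\bS}\dim M$. Proposition \ref{generic} gives $\dim M=1$. \qed

\subsection{Proof of Theorem \ref{sheaf}}
If $G_Y^\vee$ lies in a proper parabolic subgroup, then $\Fix(E)$ is empty for all irreducible $E$, and $\CF$ vanishes on $\LS^\irr$. So assume that it does not; then $Y$ is tempered.

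Let $E$ be irreducible, and let $y\in X^\vee$ be fixed by $\Gamma_E$. The moment map vanishes at $y$, as $\Gamma_E$ has no invariants in $\fg^\vee$. The ring $\CA^{G^\vee}=H^\bullet(BH)$ is finite over $H^\bullet(BG)=\on{Sym}(\fg^\vee)^{G^\vee}$. Hence all invariants of positive degree vanish at $y$.

The stabilizer of $y$ lies in no proper parabolic, so the orbit of $y$ is closed by Kempf's theorem \cite{ke}. The only closed orbit on which these invariants vanish is $G^\vee/G_Y^\vee$. The fixed points in this orbit are isolated, because $\fp^{\Gamma_E}=0$. This proves (1).

It follows that over $\LS^\irr$ the schemes $\Fix(E)$ form the affine unramified morphism $\iota$. The point operators make the cohomology sheaves of $\CF$ into $\iota_*\CO$-modules. The classes $u_i$ act by zero on all of $\CF$. So the first part of the proof of Proposition \ref{constant} shows that $\CF$ is perfect on the smooth stack $\LS^\irr$. This proves (2).

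For (3), work \'etale locally near $E$. The point operators split $\CF$ into summands indexed by $x\in\Fix(E)$, together with a summand whose fiber at $E$ is zero. The last one vanishes near $E$. The summand of $x$ has its cohomology on a smooth closed branch of $\LS_Y^\irr$, of codimension $(2g-2)\dim\fp$.

Let $E_x$ be liftable. By Theorem \ref{main}, this summand has a minimal free resolution whose length equals that codimension. By the acyclicity lemma it is a single Cohen--Macaulay module. So it is a vector bundle on the branch, and its rank is $2^{(g-1)\dim\bS}$ by \eqref{poinc}. Its cohomological degree is constant along the liftable component.

This vector bundle is the top cohomology of $\CF_{E,x}$ for the family given by the branch. So the operators of $H_1(\bS^*_E)$ act on it. By \S\ref{cliffsec}, they identify each of its fibers with the spinor module. This proves (3). \qed

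\end{document}
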